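\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bk}{\mathbf k}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
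\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}

\title[Coherent cohomology in $p$-adic analytic towers]{Coherent cohomology in $p$-adic analytic towers and forms of partial weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula, with a power saving error term, for the coherent cohomology of certain $p$-adic analytic towers of projective varieties. It gives power saving bounds for the multiplicities of non-degenerate limits of discrete series on unitary groups with a compact factor. It also gives bounds of optimal order, in the weight and in the level, for the number of Hilbert modular forms of partial weight one that are square-integrable at two places.
\end{abstract}

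\maketitle

\section{Introduction and statement of results}

We count automorphic forms whose archimedean component is a limit of discrete series. The first examples are modular forms of weight one and Hilbert modular forms of partial weight one. There is no dimension formula for such forms, and it is a long-standing problem to improve the trivial upper bound by a power. Duke~\cite{Du} did this in weight one, using that the associated Galois representations have finite image. That tool is not available in general. The method of Sarnak--Xue~\cite{SX} does not apply because the representations are tempered, and that of Calegari--Emerton~\cite{CE} does not apply because they do not contribute to Betti numbers.

They do contribute to coherent cohomology. We carry the argument of Bergeron, Linnell, L\"uck and Sauer~\cite{BLLS} over from Betti numbers to coherent cohomology, and obtain a power saving for unitary groups with a compact factor at infinity. For Hilbert modular forms the resulting bounds have the optimal order.

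\subsection{Global setup}\label{sec:setup}
Let $X$ be a connected smooth complex projective variety with fundamental group $\Gamma$. Let $E$ be a number field and $A\to X$ a polarized abelian scheme with an action of the ring of integers $\cO_E$. Our basic hypothesis is that one embedding is missing from the Lie algebra:
\begin{equation}\label{eq:H}
\text{there is $\tau\colon E\to\C$ such that the $\tau$-eigenspace of $\Lie(A)$ is zero.}
\end{equation}
Let $\fP$ be a prime of $E$ with $E_\fP=\Q_p$. We assume that $A[N]$ is constant for some $N\ge3$ prime to $p$; this holds on a finite cover of $X$.

The first homology group $L$ of a fibre of $A$ is a projective $\cO_E$-module, say of rank~$n$. Monodromy on its completion at $\fP$ is a homomorphism
\[
\phi\colon\Gamma\to\GL(L_\fP)\cong\GL_n(\Z_p).
\]
Let $\Gamma_i$ be the kernel of $\phi$ modulo $p^i$, and $X_i\to X$ the associated cover. We suppose that the closure of $\phi(\Gamma)$ has dimension $d\ge1$, so that $[\Gamma:\Gamma_i]\asymp p^{di}$. We denote by $\cE$ the flat vector bundle on $X$ with fibre $L\otimes_{\cO_E,\tau}\C$. For a coherent sheaf $\cF$ on $X$ we write $h^q(X_i,\cF)$ for the dimension of the $q$-th cohomology group of its pullback to $X_i$.

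\subsection{Growth of coherent cohomology}
Our first result concerns the tower $(X_i)$.

\begin{thm}\label{T1}
For every coherent sheaf $\cF$ on $X$ and every $q$ there is a rational number $\beta_q(\cF)\ge0$ such that
\[
h^q(X_i,\cF)=\beta_q(\cF)\,[\Gamma:\Gamma_i]+O\bigl([\Gamma:\Gamma_i]^{1-1/d}\bigr).
\]
\end{thm}

The error term is the one obtained for Betti numbers in~\cite[Theorem~1.1]{BLLS}. There a cell structure provides a finite free complex over an Iwasawa algebra, and a theorem of Harris~\cite{Ha79} estimates its homology. Coherent cohomology comes with no such complex. We construct one by viewing $X$ over a $p$-adic field, chosen so that \eqref{eq:H} forces the whole tower to be \'etale over a proper integral model.

The same complex controls the growth in a second direction.

\begin{thm}\label{T2}
Suppose that $n=2$, that $p$ is odd, and that $\Gamma$ acts on the $E$-vector space $L\otimes\Q$ with determinant one. If $\beta_q(\cF)=0$, then $h^q(X,\cF\otimes\Sym^k\cE)$ is bounded independently of $k$.
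\end{thm}

The corresponding statement for group cohomology is due to Fu~\cite{Fu}; see also~\cite{GS}, and~\cite{Ma} for an earlier power saving.

\subsection{Limits of discrete series}\label{sec:lds}
Let $F$ be a totally real field, $E$ a totally imaginary quadratic extension, and $V$ a non-degenerate Hermitian space over $E$ of dimension $n\ge2$. Assume that $V$ is definite at some real place of $F$ and indefinite at another. Put $G=\SU(V\otimes_\Q\R)$. An arithmetic subgroup $\Gamma\subset\SU(V)$ is a cocompact lattice in $G$. Choose a $\Gamma$-stable $\cO_E$-lattice $L\subset V$ and a prime $\fP$ with $E_\fP=\Q_p$, and let $\Gamma_i$ be the kernel of $\Gamma$ on $L/\fP^iL$. We write $m(\pi,\Gamma_i)$ for the multiplicity of $\pi$ in $L^2(\Gamma_i\backslash G)$.

\begin{thm}\label{T3}
Let $\pi$ be an irreducible unitary representation of $G$ with singular infinitesimal character and non-zero $\bar\partial$-cohomology. Then
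\[
m(\pi,\Gamma_i)=O\bigl([\Gamma:\Gamma_i]^{1-1/(n^2-1)}\bigr).
\]
In particular this holds for every non-degenerate limit of discrete series that is not itself a discrete series.
\end{thm}

The definition of $\bar\partial$-cohomology is recalled in Section~\ref{sec:mult}. DeGeorge and Wallach~\cite{DW} proved that $m(\pi,\Gamma_i)=o([\Gamma:\Gamma_i])$. For tempered representations the trace formula improves this only by a logarithmic factor; compare~\cite{Sa}. The power saving of~\cite{CE} is for cohomological representations, whose infinitesimal character is regular. To our knowledge, Theorem~\ref{T3} is the first power saving for limits of discrete series outside the setting of Artin representations treated in~\cite{Du,MV}.

\subsection{Hilbert modular forms of partial weight one}
Let $F$ be totally real with real places $v_1,\dots,v_r$, $r\ge2$. Let $\bk=(k_1,\dots,k_r)$ be a tuple of positive integers and $\fn$ a non-zero ideal of $\cO_F$. We denote by $S_\bk(\fn)$ the set of cuspidal automorphic representations of $\GL_2(\A_F)$ with conductor dividing $\fn$ and central character of finite order whose component at $v_j$ is the discrete series of weight $k_j$, or its limit if $k_j=1$. We take $\bk$ of \emph{partial weight one}, and number the places so that
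\[
k_1\ge2,\qquad k_r=1.
\]
No parity condition is imposed. We count those $\pi$ that are square-integrable at a second place:
\begin{equation}\label{eq:star}
\text{$k_j\ge2$ for some $j>1$, or $\pi$ is special or supercuspidal at a prime dividing $\fn$.}
\end{equation}
Thus we count all of them as soon as two of the weights are at least $2$.

\begin{thm}\label{T4}
\begin{enumerate}
\item[(a)] Fix $\fn$ and $k_2,\dots,k_r$. The number of $\pi\in S_\bk(\fn)$ satisfying \eqref{eq:star} is bounded independently of $k_1$.
\item[(b)] Fix $\fn$, $\bk$, a character $\omega$ and a prime $\fp\nmid\fn$ with $F_\fp=\Q_p$. The number of $\pi\in S_\bk(\fn\fp^i)$ with central character $\omega$ satisfying \eqref{eq:star} is $O(p^{i/2})$.
\end{enumerate}
\end{thm}

The trivial bounds are $O(k_1)$ and $O(p^i)$, and we know of no earlier improvement of either by a power. Forms of partial weight one without complex multiplication are hard to find; the first example is due to Moy and Specter~\cite{MS}. The forms with complex multiplication already show that Theorem~\ref{T4} cannot be improved.

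\begin{prop}\label{P5}
Given $\bk$ and $\fp$, there are $\fn$ and $\omega$ such that the number in Theorem~\ref{T4}(b) is $\gg p^{i/2}$, and the number in Theorem~\ref{T4}(a) is positive for infinitely many $k_1$.
\end{prop}

Our method needs a compact factor at infinity, and this is the only reason for condition \eqref{eq:star}. We do not treat the remaining forms; see Question~\ref{Q}.

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}

For $i\ge3$ put $U_i=1+p^iM_n(\Z_p)$. Let $U=U_3$ and $\Lambda=\Z_p[[U]]$. The group $U$ is uniform, so $\Lambda$ is a Noetherian domain. The rank of a $\Lambda$-module is its dimension after extending scalars to the skew field of fractions. Let $M$ be a finitely generated right $\Lambda$-module and $W$ a continuous representation of $U$ on a free $\Z_p$-module of finite rank. We put
\[
\delta(M,W)=\dim_{\Q_p}\bigl((M\otimes_\Lambda W)[1/p]\bigr).
\]
We use the theorem of Harris~\cite{Ha79,Ha00} in the form proved in~\cite[Theorem~2.1]{BLLS}.

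\begin{thm}[Harris]\label{thm:harris}
As $i\to\infty$,
\[
\delta(M,\Z_p[U/U_i])=\rank(M)\,[U:U_i]+O\bigl([U:U_i]\,p^{-i}\bigr).
\]
\end{thm}

We also need its analogue for algebraic representations. For $n=2$ and $k\equiv w \pmod 2$ let
\[
W_{k,w}=\Sym^k(\Z_p^2)\otimes{\det}^{(w-k)/2}.
\]
A scalar $t\in U$ acts on it by $t^w$. Apart from the treatment of the centre, the next result is due to Fu~\cite{Fu}, who uses completed enveloping algebras. We give a direct proof. Its third step replaces a faithfulness theorem of the kind proved in~\cite{AW}.

\begin{prop}\label{prop:weight}
Let $n=2$ and let $p$ be odd. Given $M$, for all but finitely many $w\in\Z$ we have
\[
\delta(M,W_{k,w})=\rank(M)\,(k+1)+O(1)\qquad(k\to\infty,\ k\equiv w \bmod 2).
\]
\end{prop}

\begin{proof}
\emph{Reduction to one measure on $\SL_2$.} Let $\rho=\rank(M)$. Clearing denominators gives maps $\Lambda^\rho\to M$ and $M\to\Lambda^\rho$ with torsion cokernels $M_1$ and $M_2$. By right exactness,
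\[
-\delta(M_2,W)\le\delta(M,W)-\rho\rank_{\Z_p}W\le\delta(M_1,W).
\]
A finitely generated torsion module is a quotient of a finite sum of modules $\Lambda/\mu\Lambda$ with $\mu\ne0$. So it is enough to bound the dimension of the cokernel, or equivalently of the kernel, of such a $\mu$ on $W_{k,w}[1/p]$.

We have $U=U'\times(1+p^3\Z_p)$ with $U'=U\cap\SL_2(\Z_p)$, so $\Lambda=\Z_p[[U']][[T]]$. A non-zero element of $\Z_p[[T]]$ has finitely many zeros in $p\Z_p$. Hence, for all but finitely many $w$, the character $t\mapsto t^w$ of the second factor specializes $\mu$ to a non-zero measure on $U'$. Fix such a $w$, and let $\nu$ be the image of this measure under $g\mapsto g^{-1}$. For $g=\left(\begin{smallmatrix}g_1&g_2\\ g_3&g_4\end{smallmatrix}\right)$ put $j(g,z)=g_3z+g_4$ and $gz=(g_1z+g_2)/j(g,z)$. We must bound the dimension of the kernel of
\[
(P_kf)(z)=\int_{U'}j(g,z)^kf(gz)\,d\nu(g)
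\]
on the polynomials $f\in\Q_p[z]$ of degree at most $k$.

\smallskip
\emph{Expansion as a differential operator.} Give the Tate algebra $\Z_p\langle z\rangle$ and its field of fractions the Gauss norm, and let $\partial=p\,d/dz$. Then $|\partial u|\le|u|/p$. For $g\in U'$ both $j(g,z)-1$ and $gz-z$ lie in $p^3\Z_p\langle z\rangle$. Taylor's formula gives
\[
P_kf=\sum_{l\ge0}a_{k,l}\,\partial^lf,\qquad
a_{\kappa,l}=\int_{U'}j(g,z)^\kappa\,\frac{(gz-z)^l}{p^l\,l!}\,d\nu(g).
\]
The coefficient $a_{\kappa,l}\in\Z_p\langle z\rangle$ is defined for every $\kappa\in\Z_p$, depends continuously on $\kappa$, and satisfies $|a_{\kappa,l}|\le p^{-l}$.

\smallskip
\emph{The order is bounded.} Let $z_0$ be a $p$-adic integer of degree three over $\Q_p$. It is fixed by no non-trivial element of $U'$, so $g\mapsto gz_0$ is injective on $U'$. By Kaplansky's version of the Stone--Weierstrass theorem~\cite{Ka}, the polynomials in $gz_0-z_0$ are dense in the continuous functions $U'\to\Q_p(z_0)$. If $a_{\kappa,l}(z_0)=0$ for all $l$, the measure $j(g,z_0)^\kappa d\nu$ therefore vanishes, contrary to $\nu\neq0$.

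Thus $\max_l|a_{\kappa,l}|$ is a positive continuous function on the compact set $\Z_p$. It is at least $p^{-b}$ for some $b$. Now fix $k$, write $a_l=a_{k,l}$, and let $s$ be the largest index for which $|a_s|$ is maximal. Then $s\le b$.

\smallskip
\emph{The kernel has dimension at most $s$.} Suppose that $f_0,\dots,f_s$ are linearly independent polynomials in the kernel. Their Wronskian is non-zero, so the finitely supported sequences $(\partial^lf_u)_{l\ge0}$, $0\le u\le s$, are linearly independent over $\Q_p(z)$. Some non-zero linear combination $(y_l)$ of them has $y_0=\dots=y_{s-1}=0$. Applying $\partial^e$ to the equations $P_kf_u=0$ gives, for every $e\ge0$,
\[
\sum_l a_l\,y_{l+e}+\sum_l\sum_{t=1}^e\binom et(\partial^ta_l)\,y_{l+e-t}=0.
\]
Let $m\ge s$ be the smallest index for which $|y_m|$ is maximal, and take $e=m-s$. Every term other than $a_sy_m$ has norm less than $|a_sy_m|$. In the first sum this follows from the choice of $m$ if $l<s$ and from the choice of $s$ if $l>s$. In the second it follows from $|\partial^ta_l|<|a_s|$. This is a contradiction.
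\end{proof}

Next we construct the complex to which these estimates will be applied. Let $\cY$ be a proper $\Z_p$-scheme, and let $\cY_i\to\cY$ be a compatible system of finite \'etale torsors under the groups $U/U_i$. A finite continuous $\Lambda$-module $W$ defines a locally constant \'etale sheaf $\underline W$ on $\cY$. For a coherent sheaf $\cG$, the tensor product $\cG(W)=\cG\otimes\underline W$ is again coherent, by \'etale descent. The following is a profinite form of a lemma of Nakajima~\cite{Na}; complexes of this kind are used for patching in~\cite{CG}.

\begin{lem}\label{lem:perfect}
If $\cG$ has no $p$-torsion, there is a bounded complex $C$ of finitely generated free right $\Lambda$-modules such that $H^q(\cY,\cG(W))\cong H^q(C\otimes_\Lambda W)$ for all $q$ and all finite $W$.
\end{lem}

\begin{proof}
The rings $R_i=(\Z/p^i)[U/U_i]$ are finite and local, with inverse limit $\Lambda$. Fix a finite affine open cover of $\cY$, and let $\check C(W)$ be the alternating \v Cech complex of $\cG(W)$. As $\cG$ is flat over $\Z_p$, the functor $W\mapsto\check C(W)$ is exact. It follows that $\check C(W)=\check C(R_i)\otimes_{R_i}W$ for finite $R_i$-modules $W$, and that the terms of $\check C(R_i)$ are flat over $R_i$. They are then free, since the radical of $R_i$ is nilpotent.

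A bounded complex of free $R_i$-modules is the direct sum of a contractible complex and a minimal one, that is, one whose differentials vanish modulo the radical. To see this, split the complex over the residue field and lift bases. Let $C_i$ be the minimal part of $\check C(R_i)$. The rank of $C_i^q$ is $\dim_{\mathbb F_p}H^q(\cY,\cG/p\cG)$, which is finite and independent of $i$. The minimal complexes $C_{i+1}\otimes R_i$ and $C_i$ are homotopy equivalent, hence isomorphic. Choose such isomorphisms and put $C=\varprojlim C_i$.
\end{proof}

We now use hypothesis \eqref{eq:H}. Fix an isomorphism of fields $\iota\colon\C\to\overline\Q_p$ such that $\iota\circ\tau$ induces the prime $\fP$. Since $E_\fP=\Q_p$, no other embedding of $E$ into $\overline\Q_p$ induces $\fP$. By means of $\iota$, the variety $X$, the sheaf $\cF$ and the abelian scheme $A$ with all its structure are defined over a finite extension $K$ of $\Q_p$. Let $\cO$ be its ring of integers.

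\begin{prop}\label{prop:model}
There are a proper flat $\cO$-scheme $\cX$ with generic fibre $X_K$, a lisse $\Z_p$-sheaf $\cT$ of rank $n$ on $\cX$, and a vector bundle $\widetilde\cE$ on $\cX$ with the following properties.
\begin{enumerate}
\item The pullback of $\cT$ to $X$ is the local system defined by $\phi$, and the pullback of $\widetilde\cE$ is $\cE$.
\item For every $m\ge1$ we have $\widetilde\cE/p^m\cong(\cT/p^m)\otimes\cO_\cX$.
\end{enumerate}
\end{prop}

For Shimura varieties the underlying facts are familiar. The good reduction argument goes back to Morita~\cite{Mo}, and level structures at such primes appear in~\cite{Ca,HT}.

\begin{proof}
Let $e\in\cO_E\otimes\Z_p$ be the idempotent of $\fP$. By the choice of $\iota$, hypothesis \eqref{eq:H} says that $e\Lie(A)=0$.

\smallskip
\emph{Extension of the abelian scheme.} The polarization and level structure give a morphism $X_K\to\cM$ to a fine moduli scheme of polarized abelian schemes, which is quasi-projective over $\cO$~\cite[Chapter~7]{GIT}. Choose a projective closure $\overline\cM$ of $\cM$ and a projective model $\cX_0$ of $X_K$. Let $\cX$ be the normalization of the closure of the graph of $X_K\to\cM$ in $\cX_0\times_\cO\overline\cM$. It is normal, projective and flat over $\cO$, with generic fibre $X_K$.

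We claim that $\cX$ maps into $\cM$. Let $x$ be a point of the special fibre, and let $R$ be a discrete valuation ring of the function field of $\cX$ that dominates $\cO_{\cX,x}$. After a finite extension of $R$, the generic fibre of $A$ has semistable reduction. Let $\mathcal N$ be its N\'eron model, on which $\cO_E$ acts. The module $e\Lie(\mathcal N)$ is a direct summand of a free $R$-module and vanishes generically, so it is zero. Let $T$ be the maximal torus of the geometric special fibre. If $T\ne0$, its cocharacter group is a non-zero projective $\cO_E$-module, and so $e\Lie(T)\ne0$. This is impossible. Hence the reduction is good. The polarization and level structure extend, and we obtain a morphism $\Spec R\to\cM$. Since $\overline\cM$ is separated, $x$ maps into $\cM$.

So $A$ extends to an abelian scheme $\cA\to\cX$. The action of $\cO_E$ extends because $\cX$ is normal~\cite[Proposition~I.2.7]{FC}.

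\smallskip
\emph{The local system.} The vector bundle $e\Lie(\cA)$ vanishes generically, hence everywhere. The direct factor $\cA[\fP^m]=e\cA[p^m]$ of $\cA[p^m]$ is thus a finite flat group scheme whose fibres have trivial Lie algebra. It is therefore \'etale. We put $\cT=\varprojlim\cA[\fP^m]$. Its pullback to $X$ is the local system $L_\fP$.

\smallskip
\emph{The vector bundle.} Let $\omega_{\cA^\vee}$ be the bundle of invariant differentials of the dual abelian scheme, and put $\widetilde\cE=e\,\omega_{\cA^\vee}$. Apply $e$ to the exact sequence
\[
0\to\omega_{A^\vee}\to H_1^{\mathrm{dR}}(A/X)\to\Lie(A)\to0.
\]
This identifies the pullback of $\widetilde\cE$ to $X$ with the $\tau$-eigenspace of $H_1^{\mathrm{dR}}(A/X)$, which is~$\cE$.

Over $\cX\otimes\Z/p^m$, the bundle $\widetilde\cE/p^m$ is the sheaf of invariant differentials of the Cartier dual of $\cA[\fP^m]$. A section of $\cA[\fP^m]$ is a homomorphism from this dual to $\mu_{p^m}$. Pulling back $dt/t$ defines a map $(\cT/p^m)\otimes\cO_\cX\to\widetilde\cE/p^m$. \'Etale locally $\cA[\fP^m]$ is $(\Z/p^m)^n$ and its dual is $\mu_{p^m}^n$, so this map is an isomorphism.
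\end{proof}

\begin{proof}[Proofs of Theorems~\ref{T1} and~\ref{T2}]
For $i\ge3$ let $\cY_i\to\cX$ be the finite \'etale scheme of bases of $\cT/p^i$, and put $\cY=\cY_3$. Then $\cY_i\to\cY$ is a torsor under $U/U_i$. The complex fibre $Y_i$ of $\cY_i$ is a disjoint union of copies of $X_i$, so
\begin{equation}\label{eq:copies}
\frac{h^q(Y_i,\cF)}{|\GL_n(\Z/p^i)|}=\frac{h^q(X_i,\cF)}{[\Gamma:\Gamma_i]}.
\end{equation}
Extend $\cF$ to a coherent sheaf without $p$-torsion on $\cX$, and let $\cG$ be its pullback to $\cY$. Let $C$ be the complex of Lemma~\ref{lem:perfect}. Put $c_q=\rank(C^q)$ and $M^q=\coker(C^q\to C^{q+1})$. By additivity of the rank,
\begin{equation}\label{eq:rank}
\rho_q:=\rank H^q(C)=\rank(M^{q-1})+\rank(M^q)-c_{q+1}.
\end{equation}

Let $W$ be a continuous representation of $U$ on a free $\Z_p$-module of finite rank. Suppose that $\cH$ is a coherent sheaf without $p$-torsion on $\cY$ such that $\cH/p^m\cong\cG(W/p^m)$ for all $m$. By Lemma~\ref{lem:perfect}, the groups $H^q(\cY,\cH/p^m)$ and $H^q(C\otimes_\Lambda W/p^m)$ have the same order. The long exact sequences for multiplication by $p^m$ show that these orders are $p^{ma+O(1)}$ and $p^{ma'+O(1)}$, where $a$ and $a'$ are the $\Z_p$-ranks of $H^q(\cY,\cH)$ and $H^q(C\otimes_\Lambda W)$. Hence $a=a'$. Writing $a'$ in terms of cokernels, as in~\cite[Section~2]{BLLS}, we obtain
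\begin{equation}\label{eq:main}
[K:\Q_p]\,h^q(Y_3,\cH)=\delta(M^{q-1},W)+\delta(M^q,W)-c_{q+1}\rank_{\Z_p}W.
\end{equation}

First take $W=\Z_p[U/U_i]$, and for $\cH$ the direct image of the pullback of $\cG$ to $\cY_i$. By \eqref{eq:rank}, \eqref{eq:main} and Theorem~\ref{thm:harris},
\[
[K:\Q_p]\,h^q(Y_i,\cF)=\rho_q\,[U:U_i]+O\bigl([U:U_i]\,p^{-i}\bigr).
\]
Together with \eqref{eq:copies} and $[\Gamma:\Gamma_i]\asymp p^{di}$, this proves Theorem~\ref{T1} with
\[
\beta_q(\cF)=\frac{\rho_q}{[K:\Q_p]\,|\GL_n(\Z/p^3)|}.
\]

Now assume the hypotheses of Theorem~\ref{T2}, so that $\rho_q=0$. Choose one even and one odd integer for which Proposition~\ref{prop:weight} holds for both $M^{q-1}$ and $M^q$. Let $w$ be the one with the parity of $k$. By Proposition~\ref{prop:model}(2) we may take
\[
W=W_{k,w},\qquad \cH=\cG\otimes\Sym^k\widetilde\cE\otimes(\det\widetilde\cE)^{(w-k)/2}.
\]
The line bundle $\det\cE$ on $X$ is trivial. So \eqref{eq:rank}, \eqref{eq:main} and Proposition~\ref{prop:weight} give $h^q(Y_3,\cF\otimes\Sym^k\cE)=O(1)$. Pullback along the finite \'etale cover $Y_3\to X$ is injective on cohomology, and the theorem follows.
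\end{proof}

\section{Relation with limit multiplicities}\label{sec:mult}

We use the notation of Section~\ref{sec:lds}. Let $K_\infty\subset G$ be a maximal compact subgroup, and fix an invariant complex structure on $D=G/K_\infty$. Passing to a subgroup of finite index in $\Gamma$ can only increase multiplicities, and it changes $[\Gamma:\Gamma_i]$ by a bounded factor. So we may assume that $\Gamma$ acts trivially on $L/NL$ for some $N\ge3$ prime to $p$. Then $\Gamma$ is torsion-free, and $X=\Gamma\backslash D$ is a smooth projective variety.

We recall the family of abelian varieties on $X$; see~\cite{Sh}. Let $h$ be the Hermitian form. Choose a totally imaginary $\vartheta\in E^\times$ such that $\psi=\mathrm{Tr}_{E/\Q}(\vartheta h)$ is integral on $L$. A point of $D$ is an orthogonal splitting of $V_v$ into a positive and a negative part for each real place $v$ of $F$. It determines a unique complex structure $J$ on $V\otimes\R$ that acts on each part by a square root of $-1$ in $E_v$ and makes $\psi(Jx,x)$ positive definite. The tori $(V\otimes\R,J)/L$ are polarized abelian varieties with an action of $\cO_E$. Changing the sign of $\vartheta$ at $v$ conjugates the complex structure that this family defines on the factor of $D$ at $v$. We can therefore choose $\vartheta$ so that the family is holomorphic. It descends to an abelian scheme $A\to X$ with monodromy $L$.

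Let $v$ be a place at which $V$ is definite. Then $J$ is a scalar on $V_v$, so only one of the two embeddings of $E$ above $v$ occurs in $\Lie(A)$. The other one satisfies \eqref{eq:H}, and we are in the situation of Section~\ref{sec:setup}. The homomorphism $\phi$ is injective. By strong approximation the closure of its image is open in $\SL_n(\Z_p)$, so $d=n^2-1$.

Let $\fq$ be the sum of the complexified Lie algebra of $K_\infty$ and the antiholomorphic tangent space of $D$. An irreducible representation $\sigma$ of $K_\infty$ defines a holomorphic vector bundle $\cW_\sigma$ on $X$, and
\begin{equation}\label{eq:matsushima}
h^q(X_i,\cW_\sigma)=\sum_\pi m(\pi,\Gamma_i)\,\dim H^q(\fq,K_\infty;\pi\otimes\sigma).
\end{equation}
Here $\pi$ runs over the unitary dual of $G$, and cohomology is taken of the $K_\infty$-finite vectors. One says that $\pi$ has non-zero \emph{$\bar\partial$-cohomology} if $H^q(\fq,K_\infty;\pi\otimes\sigma)\ne0$ for some $q$ and $\sigma$. Every non-degenerate limit of discrete series has this property. For these facts see~\cite{Ha90,BHR}.

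\begin{lem}\label{lem:zero}
Suppose that $H^*(\fq,K_\infty;\pi_0\otimes\sigma)\neq0$ for some irreducible unitary $\pi_0$ with singular infinitesimal character. Then $\beta_q(\cW_\sigma)=0$ for all $q$.
\end{lem}

\begin{proof}
By the Casselman--Osborne lemma~\cite{CO}, every $\pi$ contributing to \eqref{eq:matsushima} has the infinitesimal character of $\pi_0$. By theorems of Harish-Chandra there are only finitely many such $\pi$, and none of them is square-integrable. It remains to see that $m(\pi,\Gamma_i)=o([\Gamma:\Gamma_i])$ for each of them. This is the theorem of DeGeorge and Wallach~\cite{DW}. We recall the argument, which is not affected by compact factors.

Let $\xi$ be a unit vector of $\pi$ and $\Omega\subset G$ a compact neighbourhood of $1$. Put $f(g)=1_\Omega(g)\overline{\langle\pi(g)\xi,\xi\rangle}$ and $I=\|f\|_2^2=\langle\pi(f)\xi,\xi\rangle$. The $\Gamma_i$ are normal in the cocompact lattice $\Gamma$ and have trivial intersection. So for large $i$ no non-trivial element of $\Gamma_i$ is conjugate into $\Omega\Omega^{-1}$. The square of the Hilbert--Schmidt norm of $f$ on $L^2(\Gamma_i\backslash G)$ is then $\vol(\Gamma_i\backslash G)\,I$. It is at least $m(\pi,\Gamma_i)I^2$, whence $m(\pi,\Gamma_i)\le\vol(\Gamma_i\backslash G)/I$. Finally $I\to\infty$ as $\Omega$ exhausts $G$.
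\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Choose $q$ and $\sigma$ with $H^q(\fq,K_\infty;\pi\otimes\sigma)\ne0$. By \eqref{eq:matsushima} we have $m(\pi,\Gamma_i)\le h^q(X_i,\cW_\sigma)$. Now apply Theorem~\ref{T1} and Lemma~\ref{lem:zero}.
\end{proof}

\section{Hilbert modular forms}

The proof of Theorem~\ref{T4}(b) uses a lower bound for spaces of fixed vectors. Let $K_p(i)\subset\GL_2(\Z_p)$ be the principal congruence subgroup of level $p^i$. The conjugation used below is a familiar device; compare~\cite{Ma}.

\begin{lem}\label{lem:fixed}
Let $i\ge1$, and let $\pi_p$ be an infinite-dimensional irreducible smooth representation of $\GL_2(\Q_p)$. Suppose that its conductor divides $p^{2i}$ and that its central character is trivial on $1+p^i\Z_p$. Then $\dim\pi_p^{K_p(i)}\ge(p-1)p^{i-1}$.
\end{lem}

\begin{proof}
We use the Kirillov model for an additive character $\psi_p$ with kernel $\Z_p$. The new vector $u$ is a non-zero constant on $\Z_p^\times$. The matrices in $\GL_2(\Z_p)$ with lower left entry in $p^{2i}\Z_p$ act on $u$ through the central character, evaluated at the lower right entry~\cite{Cas}. Hence the translate $u'(y)=u(p^iy)$ of $u$ by $\mathrm{diag}(p^i,1)$ is fixed by $K_p(i)$. As $K_p(i)$ is normal in $\GL_2(\Z_p)$, the unipotent translates $\psi_p(by)u'(y)$ with $b\in\Z_p$ are fixed too. Their restrictions to $p^{-i}\Z_p^\times$ span the functions invariant under translation by $\Z_p$, a space of dimension $(p-1)p^{i-1}$.
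\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
In case (a) choose any prime $\fp\nmid2\fn$ with $F_\fp=\Q_p$. Only finitely many central characters occur in this case, so in both cases we may fix the central character $\omega$. There are also only finitely many possibilities for the place in \eqref{eq:star}. So we may fix a place $v\ne v_1,\fp$ and count only the set $S$ of those $\pi$ that are square-integrable at $v$.

\smallskip
\emph{Transfer to a unitary group.} Let $B$ be the quaternion algebra over $F$ ramified exactly at $v_1$ and $v$, and let $B^1$ be its group of elements of norm one. Choose a totally imaginary quadratic extension $E/F$ that is split at $\fp$ and non-split at $v$. It embeds in $B$. The reduced norm makes $V=B$ a Hermitian plane over $E$, and right multiplication identifies $B^1$ with $\SU(V)$. The space $V$ is definite at $v_1$ and indefinite at $v_r$. We take $\fP$ above $\fp$ and $\tau$ above $v_1$.

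The group $G=B^1(F\otimes\R)$ is a product of copies of $\SU(2)$ and $\SL_2(\R)$. Let $\pi_\bk$ be the representation of $G$ whose factor at $v_j$ is $\Sym^{k_j-2}$ if $B$ ramifies at $v_j$, and the holomorphic discrete series or limit of discrete series of lowest weight $k_j$ otherwise. Its infinitesimal character is singular because $k_r=1$. It has non-zero $\bar\partial$-cohomology in degree $0$, with $\sigma$ the dual of its lowest $K_\infty$-type.

By Jacquet and Langlands~\cite{JL}, each $\pi\in S$ transfers to an automorphic representation $\pi^B$ of $B^\times(\A_F)$ with central character $\omega$, and the transfer is injective. The restriction of $\pi^B_\infty$ to $G$ contains $\pi_\bk$. Since the transfer preserves conductors, there is a compact open subgroup $K^\fp$ of the finite ad\`eles of $B^\times$ away from $\fp$, depending only on $B$ and $\fn$, that fixes a non-zero vector in every $\pi^B$.

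\smallskip
\emph{From automorphic representations to multiplicities.} Put $K_f=K^\fp\cdot\Z_p^\times\SL_2(\Z_p)$. This is a compact open subgroup, and it contains $K(i)=K^\fp K_p(i)$ for $i\ge3$. Choose finitely many finite ad\`eles $g_t$ such that
\[
B^\times(\A_F)=\bigcup_tB^\times\,\R_{>0}^r\,G\,g_tK_f,
\]
and put
\[
\Gamma^t=B^1\cap g_tK_fg_t^{-1},\qquad\Gamma^t_i=B^1\cap g_tK(i)g_t^{-1}.
\]
For a suitable lattice $L$, the groups $\Gamma^t_i$ form the tower of Section~\ref{sec:lds} for $\Gamma^t$. By strong approximation, the component at $\fp$ of $g_t^{-1}\Gamma^tg_t$ is dense in $\SL_2(\Z_p)$. It follows that an automorphic form $\varphi$ with central character $\omega$ that is invariant under $K(i)$ is determined by the functions $x\mapsto\varphi(xg_t)$ on $\Gamma_i^t\backslash G$. Therefore
\begin{equation}\label{eq:count}
\sum_{\pi\in S}\dim\pi_\fp^{K_p(i)}\le\sum_tm(\pi_\bk,\Gamma_i^t)\qquad(i\ge3).
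\end{equation}

\smallskip
\emph{The level.} By Theorem~\ref{T3}, the right side of \eqref{eq:count} is $O(p^{2i})$. For large $i$, Lemma~\ref{lem:fixed} shows that each $\pi\in S$ of conductor dividing $\fn\fp^{2i}$ contributes at least $(p-1)p^{i-1}$ to the left side. So there are $O(p^i)$ such $\pi$. This proves (b).

\smallskip
\emph{The weight.} In case (a) every $\pi\in S$ is unramified at $\fp$. By \eqref{eq:count} with $i=3$, it is enough to bound $m(\pi_\bk,\Gamma)$ for a fixed arithmetic group $\Gamma$, which we may shrink as in Section~\ref{sec:mult}. Let $\cW=\cW_\sigma$ be the bundle attached to the weight $(2,k_2,\dots,k_r)$. The compact factor $\SU(2)$ at $v_1$ acts on $V\otimes_{E,\tau}\C$ by its standard representation. So the bundle attached to $\bk$ is $\cW\otimes\Sym^{k_1-2}\cE$, and \eqref{eq:matsushima} gives
\[
m(\pi_\bk,\Gamma)\le h^0(X,\cW\otimes\Sym^{k_1-2}\cE).
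\]
We have $\beta_0(\cW)=0$ by Lemma~\ref{lem:zero}. Theorem~\ref{T2} now bounds the right side independently of $k_1$.
\end{proof}

\section{Forms with complex multiplication}

\begin{proof}[Proof of Proposition~\ref{P5}]
Choose a totally imaginary quadratic extension $E/F$ in which $\fp$ splits, and a finite place $v$ of $F$ that is inert in $E$. The totally positive units of $F$ have finite index in $\cO_E^\times$. Hence $E$ has a unitary Hecke character $\xi$ with archimedean component $\prod_j(z_j/|z_j|)^{k_j-1}$. After multiplying by a character of finite order, we may assume that $\xi$ is unramified above $\fp$ and that $\xi_v$ does not factor through the norm. Its automorphic induction $\pi(\xi)$ is cuspidal of weight $\bk$ and supercuspidal at $v$~\cite[\S12]{JL}. Let $\fn$ be its conductor and $\omega$ its central character.

There are $\gg p^i$ ring class characters $\chi$ of $E$ of conductor dividing $\fp^i$, because $[\cO_E^\times:\cO_F^\times]$ is finite. They are trivial on $\A_F^\times$ and at $v$. So each $\pi(\xi\chi)$ lies in $S_\bk(\fn\fp^{2i})$, has central character $\omega$, and satisfies \eqref{eq:star}. At most two characters $\chi$ give the same representation. This proves the first assertion.

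Let $e$ be twice the number of roots of unity in $E$. The character $(z_1/|z_1|)^e$ is trivial on $\cO_E^\times$, so it is the archimedean component of an everywhere unramified Hecke character $\eta$. For all $l\ge0$ the representation $\pi(\xi\eta^l)$ has conductor $\fn$, has weight $(k_1+le,k_2,\dots,k_r)$, and is supercuspidal at $v$. This proves the second assertion.
\end{proof}

If $k_2=\dots=k_r=1$ and $\pi$ is a principal series at every finite place, then $\pi$ transfers to no quaternion division algebra. It occurs only on Hilbert modular varieties, whose abelian schemes do not satisfy \eqref{eq:H}. The following question is therefore left open.

\begin{quest}\label{Q}
Does Theorem~\ref{T4} hold without condition \eqref{eq:star}?
\end{quest}

\end{document}
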